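\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\bd}{\partial}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Sq}{\mathrm{Sq}}

\title[Aspherical topological manifolds and relative hyperbolicity]
{Aspherical topological manifolds, relative hyperbolicity, simplicial
volume and triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend relative strict hyperbolization to all compact topological
manifolds of dimension other than five, triangulable or not. Here are
four consequences.

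(I) For $n\neq 4$, every closed aspherical topological $n$--manifold $B$
is a retract of a closed aspherical $(n{+}1)$--manifold whose simplicial
volume is nonzero and whose fundamental group is hyperbolic relative to
$\pi_1(B)$.

(II) For $n\neq 4$, a closed aspherical topological $n$--manifold that
bounds is the incompressible boundary of a compact aspherical manifold.

(III) For $n\neq 5$, every closed connected topological $n$--manifold $M$
is cobordant to a closed aspherical manifold that has hyperbolic
fundamental group and maps to $M$ with degree one.

(IV) For $n\ge 7$ there is a closed aspherical $n$--manifold with
hyperbolic fundamental group and no triangulable finite cover.

Outside dimension four, (I) settles a question of Belegradek and (II) one
of Davis, Fowler and Lafont.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolization of polyhedra is a very flexible source of
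high-dimensional aspherical manifolds with hyperbolic or relatively
hyperbolic fundamental groups (see Gromov~\cite{Gro}, Davis and
Januszkiewicz~\cite{DJ}, Charney and Davis~\cite{CD}, Davis,
Januszkiewicz and Weinberger~\cite{DJW}, and Belegradek~\cite{Bel07}).
Its input is a triangulation. Belegradek~\cite[Theorem~1.1]{Bel06} used
it to make any closed aspherical triangulated manifold a retract of a
closed aspherical manifold, one dimension higher, with nonzero simplicial
volume and the same peripheral subgroups. He left open whether this can be
done for topological manifolds.

Since then Manolescu~\cite{Man} has shown that there are nontriangulable
manifolds in all dimensions $\ge5$, and Davis, Fowler and
Lafont~\cite{DFL} have found aspherical ones in all dimensions $\ge 6$. We
remove the triangulation from Belegradek's theorem in every dimension but
one.

\begin{thm}\label{thm:intro}
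Let $B$ be a closed aspherical topological $n$--manifold, $n\ge1$, with
$\pi_1(B)$ hyperbolic relative to $H_1,\dots,H_k$. If $n=4$, assume that
$B$ is triangulable. Then $B$ is a bicollared submanifold of a closed
aspherical $(n{+}1)$--manifold $N$ such that
\begin{itemize}
\item $B$ is a retract of $N$,
\item the simplicial volume of $N$ is positive, and
\item $H_1,\dots,H_k$ form a relatively hyperbolic structure on
$\pi_1(N)$.
\end{itemize}
\end{thm}

For a nontriangulable $4$--manifold $B$ the question remains open; there
we only obtain $N$ of dimension $6$. Theorem~\ref{thm:intro} comes from
the case $W=B\times[0,1]$ of a stronger statement, in which the boundary
need not be aspherical or incompressible.

\begin{thm}\label{thm:closing}
Let $W$ be a compact aspherical topological $n$--manifold with nonempty
boundary, $n\ge2$. If $n=5$, assume that $\bd W$ is triangulable. Then $W$
embeds in a closed aspherical $n$--manifold $N$ such that
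\begin{itemize}
\item $W$ is a retract of $N$,
\item the simplicial volume of $N$ is positive, and
\item $\pi_1(N)$ is hyperbolic relative to the single subgroup
$\pi_1(W)$.
\end{itemize}
In particular, $\pi_1(N)$ is hyperbolic if $\pi_1(W)$ is.
\end{thm}

The closest earlier result is the hyperbolic reflection group trick of
Avramidi, Okun and Schreve~\cite[Theorem~D]{AOS}. It makes $W$ a retract
of a closed aspherical manifold of the same dimension, and it preserves
hyperbolicity (and residual finiteness, which we do not address). Like the
original trick of Davis~\cite{Dav}, it needs a triangulation of $\bd W$,
and its output contains many copies of $W$. For nontriangulable $\bd W$,
even the first conclusion of Theorem~\ref{thm:closing} seems to be new.

Both theorems rest on Theorem~\ref{thm:main}, a relative strict
hyperbolization for topological manifolds, which also gives (II) and
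(III). For triangulated manifolds these two statements are due
to~\cite{DJW} and~\cite{CD} respectively. Whether (II) holds without a
triangulation was asked in~\cite[Section~2, Remark~(c)]{DFL}. Item (IV) is
motivated by Lafont and Ruffoni~\cite{LR}, who asked whether the manifolds
of~\cite{DFL} have triangulable finite covers. Our examples are different
ones, and they use the recent discovery of hyperbolic groups that are not
residually finite~\cite{OAI,ST}.

The idea of the proof is to hyperbolize one chart at a time. Cover a
manifold by finitely many open sets on which the Kirby--Siebenmann class
vanishes, and hyperbolize over the first of them. The unfinished part of
the new manifold lies over the other sets, so it has a cover of the same
kind with one set fewer, and we repeat. Each step uses a new PL structure,
unrelated to the previous ones, so the metrics of the pieces do not fit
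together. What survives is a homotopy-theoretic property, isolated in
Section~\ref{sec:pairs}. A forerunner of this scheme is the construction
in~\cite{DFL}, where two particular hyperbolized pieces are glued along an
aspherical boundary by a homeomorphism that is not PL.

\section{Relative strict hyperbolization}\label{sec:rsh}

Manifolds are topological unless stated otherwise, and aspherical spaces
are connected. We write $\tau_M$ for the stable tangent bundle of $M$. A
map $f\colon M'\to M$ of manifolds, possibly of different dimensions, is
\emph{tangential} if $f^*\tau_M\cong\tau_{M'}$. Tangential maps pull back
the Kirby--Siebenmann class $\Delta(M)\in H^4(M;\Z/2)$. A manifold of
dimension $\ge6$, which may be noncompact and may have boundary, admits a
PL structure if and only if $\Delta(M)=0$ (see Kirby and
Siebenmann~\cite[Essay~IV, Section~10]{KS}).

Fix $n\ge2$. Strict hyperbolization depends on a building block, which is
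a hyperbolic manifold with corners. We take an $(n{+}1)$--dimensional
block that is stably parallelizable and has connected faces, as provided
by Bustamante, Reyes and Riolo~\cite[Theorem~D, Corollary~1.8]{BRR}. (This
choice is not needed for Theorems~\ref{thm:intro} and~\ref{thm:closing};
see Remark~\ref{rmk:block}.) To a finite simplicial complex $P$ of
dimension $\le n+1$ the procedure assigns a polyhedron $\HH(P)$ and a map
$h\colon\HH(P)\to P$ with the following properties
(see~\cite[Section~7]{CD} and~\cite[Section~2]{Bel07}).
\begin{itemize}
\item[(H1)] $\HH(P)$ is a finite piecewise hyperbolic complex and is
locally $\CAT(-1)$.
\item[(H2)] If $P_0\subset P$ is a subcomplex, then
$h^{-1}(P_0)=\HH(P_0)$.
\item[(H3)] For a simplex $\sigma$, the space $\HH(\sigma)$ is a connected
PL manifold of the same dimension, and its link in $\HH(P)$ is PL
homeomorphic to the link of $\sigma$ in $P$.
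\item[(H4)] Over a small conical neighborhood of each vertex, $h$ is a PL
homeomorphism.
\end{itemize}

Let $L$ be a subcomplex of a finite complex $K$, and let $cL$ be the cone
on $L$ with apex $o$. Define $R(K,L)$ by deleting from $\HH(K\cup cL)$ a
small open conical neighborhood of $h^{-1}(o)$. By (H4) the frontier of
this neighborhood is a copy of $L$. Following $h$ by the projection away
from $o$ gives a map
\[
\rho\colon R(K,L)\to K
\]
that is the identity on $L$. If $L$ is empty, $R(K,L)$ is just $\HH(K)$.
By (H3), $\rho$ is a bijection on components. By (H2), for any subcomplex
$J\subset K$,
\begin{equation}\label{eq:preimage}
\rho^{-1}(J)=R(J,J\cap L),\qquad \rho^{-1}(J)\cap L=J\cap L .
\end{equation}
We need one more property.
\begin{itemize}
\item[(H5)] If $K$ is a compact PL $(n{+}1)$--manifold, then $R(K,\bd K)$
is a PL manifold with boundary $\bd K$, and $\rho$ is tangential.
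\end{itemize}
Indeed, by~\cite[Section~4, (C1), (C2)]{Bel07} the stable tangent bundle
of $R(K,\bd K)$ is the sum of the pullbacks of those of $K$ and of the
block (compare~\cite[Theorem~A]{BRR}).

It is convenient to keep track of a cobordism.

\begin{defn}\label{defn:mod}
Let $M$ and $M'$ be compact $n$--manifolds. A \emph{modification from $M$
to $M'$} is a compact $(n{+}1)$--manifold $Q$ with
\[
\bd Q=M\cup M',\qquad M\cap M'=\bd M=\bd M',
\]
together with a tangential retraction $g\colon Q\to M$ such that
$g|_{M'}$ is a bijection on components.
\end{defn}

The map $g|_{M'}$ is then tangential and is the identity on the boundary.
It has degree one mod $2$, and has degree one if $M$ is oriented. The
\emph{trivial modification} is $M\times[0,1]$ with the segments
$\{x\}\times[0,1]$, $x\in\bd M$, collapsed to points; here $M'=M$ and
$g|_{M'}$ is the identity.

The next lemma is a relative form of Gromov's construction of a cobordism
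by hyperbolizing a cone~\cite{Gro,DJ}.

\begin{lem}\label{lem:PL}
If $V$ is a compact triangulated PL $n$--manifold, then $Q=R(V,V)$ with
the map $\rho\colon Q\to V$ is a modification from $V$ to the PL manifold
$R(V,\bd V)$.
\end{lem}

\begin{proof}
Away from $o$, the cone $cV$ is a PL $(n{+}1)$--manifold with boundary
$V\cup c\bd V$. By (H3), away from $h^{-1}(o)$ the space $\HH(cV)$ is a PL
manifold with boundary $\HH(V\cup c\bd V)$. Deleting the conical
neighborhood leaves a compact PL manifold bounded by
$V\cup_{\bd V}R(V,\bd V)$, and $\rho$ retracts it onto $V$.

To see that $\rho$ is tangential, triangulate $K=V\times[0,1]$ so that
$V=V\times\{0\}$ is a subcomplex. Then $cV\subset c\bd K$, so $Q$ is a
codimension zero submanifold of $R(K,\bd K)$, and (H5) applies.
\end{proof}

Call a compact subset $V$ of an $n$--manifold $M$ a \emph{domain} if $V$
and $\overline{M\setminus V}$ are $n$--manifolds that meet along a
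properly embedded bicollared hypersurface, the \emph{frontier} of $V$. A
domain may meet $\bd M$. Derived neighborhoods of compact subpolyhedra of
a PL manifold are domains (see~\cite[Chapter~3]{RS}).

\begin{lem}\label{lem:glue}
Let $(Q,g)$ be a modification from $M_0$ to $M$, let $V\subset M$ be a
domain, and let $(Q_V,g_V)$ be a modification from $V$ to $V'$. Then
$Q'=Q\cup_VQ_V$ is a modification from $M_0$ to
$\overline{M\setminus V}\cup V'$, with retraction $g\circ r$, where
$r=\mathrm{id}\cup g_V\colon Q'\to Q$.
\end{lem}

\begin{proof}
Since $\bd V$ is bicollared in $\bd Q$ and in $\bd Q_V$, the space $Q'$ is
a manifold, and its boundary is as required. The condition on components
holds because $g_V|_{V'}$ satisfies it and is the identity on the
frontier.

The bundles $\tau_{Q'}$ and $r^*\tau_Q$ agree over $Q$. They are
isomorphic over $Q_V$, where both are $g_V^*\tau_V$. Over $V$ the two
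identifications differ by an automorphism of $\tau_V$. Pull this
automorphism back by $g_V$ and use it to correct the second
identification. The two then fit together, so $r$ is tangential.
\end{proof}

\section{Hyperbolic pairs}\label{sec:pairs}

We use Bowditch's definition of relative
hyperbolicity~\cite[Definition~2]{Bow}: the group acts on a connected,
fine, hyperbolic graph with finite edge stabilizers and finitely many
orbits of edges, and the peripheral subgroups represent the infinite
vertex stabilizers. A graph is \emph{fine} if each edge lies in only
finitely many circuits of any given length. Trivial groups may be freely
added to or removed from the peripheral family. Dru\c{t}u and
Sapir~\cite[Corollary~1.14]{DS} proved the following transitivity.
\begin{itemize}
\item[(T)] If a finitely generated group $G$ is hyperbolic relative to
$G_1,\dots,G_m$, and each $G_i$ is hyperbolic relative to a finite family
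$\mathcal P_i$, then $G$ is hyperbolic relative to
$\bigcup_i\mathcal P_i$.
\end{itemize}

In this section a \emph{pair} is a pair of compact ANRs. These include
compact manifolds and polyhedra, are closed under forming adjunction
spaces, and have the homotopy types of finite complexes~\cite{West}.

\begin{defn}
A pair $(Y,K)$ is \emph{good} if
\begin{itemize}
\item all components of $Y$ and of $K$ are aspherical,
\item each component of $K$ is $\pi_1$--injective in $Y$, and
\item for each component $Y_0$ of $Y$, the group $\pi_1(Y_0)$ is
hyperbolic relative to the fundamental groups of the components of
$K\cap Y_0$.
\end{itemize}
A pair $(X,A)$ is \emph{hyperbolic} if $(\hat X\cup_\phi K,K)$ is good for
every finite cover $(\hat X,\hat A)$ of $(X,A)$, every compact ANR $K$
with aspherical components, and every map $\phi\colon\hat A\to K$.
\end{defn}

Nothing is assumed about $A$ or about the effect of $\phi$ on fundamental
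groups. This is what makes the notion stable under gluing.

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item If $(X_0,A_0)$ is hyperbolic and $(X_0,A_0)\subset(X,A)$ with both
inclusions homotopy equivalences, then $(X,A)$ is hyperbolic.
\item If $X=X_0\cup A$ and $(X_0,X_0\cap A)$ is hyperbolic, then so is
$(X,A)$.
\item If $(X,A)$ and $(X',X)$ are hyperbolic, then so is $(X',A)$.
\end{enumerate}
\end{lem}

\begin{proof}
The inclusion $\hat X_0\cup_\phi K\to\hat X\cup_\phi K$ is a homotopy
equivalence in (1), by the gluing theorem, and a homeomorphism in (2).

For (3), take a finite cover of $X'$ and a map $\phi\colon\hat A\to K$.
Put $Y=\hat X\cup_\phi K$ and $Y'=\hat X'\cup_\phi K$. The pair $(Y,K)$ is
good, so $Y$ has aspherical components. The space $Y'$ is obtained by
attaching $\hat X'$ to $Y$ along the natural map $\hat X\to Y$, so
$(Y',Y)$ is good. By (T), $(Y',K)$ is good.
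\end{proof}

The proof of the next proposition adapts arguments
of~\cite[Section~2]{DJW} and~\cite{Bel07}, which concern the case where
$\phi$ is the identity. Gluing in an aspherical space along a compressible
link is the idea behind~\cite[Theorem~D]{AOS}.

\begin{prop}\label{prop:hyp}
The pair $(R(K_0,L_0),L_0)$ is hyperbolic for every finite simplicial pair
$(K_0,L_0)$ to which Section~\ref{sec:rsh} applies.
\end{prop}

\begin{proof}
Triangulate $Z_0=\HH(K_0\cup cL_0)$ by geodesic simplices. We may take the
deleted conical neighborhood to be a small metric ball. Let $(R,L)$ be a
finite cover of $(R(K_0,L_0),L_0)$, and let $\phi\colon L\to K$ be as in
the definition. Up to homotopy we may assume that $K$ is a finite complex
and $\phi$ is cellular, and we may replace $R\cup_\phi K$ by
\[
Y=R\cup(L\times[0,1])\cup_\phi K .
\]
We treat one component at a time, so assume that $Y$ is connected and is
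not a component of $K$.

For a connected cover $Y'$ of $Y$, let $Z(Y')$ be the result of collapsing
each component of the preimage of $K$ to a point, called a \emph{cone
point}. The simplices of $Z_0$ lift to $Z(Y')$ and make it a piecewise
hyperbolic complex with finitely many shapes. Away from the cone points it
is locally isometric to $Z_0$.

The link of a cone point is a disjoint union of covers of components of
the link $L_0$, and $L_0$ is $\CAT(1)$ by (H1). A cover of a $\CAT(1)$
complex is locally $\CAT(1)$ and has no closed geodesic shorter than
$2\pi$, so it is $\CAT(1)$~\cite[II.5.4]{BH}. Thus $Z(Y')$ is complete and
locally $\CAT(-1)$~\cite[II.5.2]{BH}, and its universal cover is
$\CAT(-1)$~\cite[II.4.1]{BH}.

\emph{Step 1: $\pi_1$--injectivity.}
Let $\tilde Z$ be the universal cover of $Z(Y)$, and let $Y'\to Y$ be its
pullback under $Y\to Z(Y)$. Over each cone point $v$ of $\tilde Z$ lies a
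homeomorphic copy $K_v$ of a component of $K$, and every component occurs.
Let $B_v$ be the small open ball about $v$ and $S_v$ its boundary sphere.

Collapsing all $K_w$ with $w\ne v$ maps $Y'$ onto the union of
$\tilde Z\setminus B_v$ and the mapping cylinder of $S_v\to K_v$.
Projection along geodesics towards $v$ retracts $\tilde Z\setminus B_v$
onto $S_v$. Hence $K_v$ is a retract of $Y'$, and $\pi_1(K_v)$ injects
into $\pi_1(Y')\subset\pi_1(Y)$.

\emph{Step 2: asphericity.}
Let $\tilde Y$ be the universal cover of $Y$, and put $Z=Z(\tilde Y)$. By
Step~1 the components of the preimage of $K$ in $\tilde Y$ are
contractible, so $\tilde Y\to Z$ is a homotopy equivalence. (The weak and
metric topologies on $Z$ give the same homotopy type~\cite{Dow}.)
Therefore $Z$ is simply connected, hence $\CAT(-1)$, hence contractible.
So $Y$ is aspherical.

\emph{Step 3: relative hyperbolicity.}
The group $\pi_1(Y)$ acts on $Z$ with finitely many orbits of simplices,
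and freely away from the cone points. Orbits of cone points correspond to
components of $K$, and the stabilizers are the fundamental groups of these
components. The $1$--skeleton $\Gamma$ of $Z$ is quasi-isometric to
$Z$~\cite[I.7.45]{BH}, so it is hyperbolic, and its edge stabilizers are
trivial. It remains to show that $\Gamma$ is fine.

Let $\ell$ be the maximal length of an edge. Choose $\epsilon>0$ such
that, for every vertex $v$, the $2\epsilon$--ball about $v$ is a ball in
the hyperbolic cone on the link of $v$ and meets only edges containing
$v$. Suppose that a circuit with at most $k$ edges enters $v$ along $e$
and leaves along $e'$. The rest of the circuit is a path of length at most
$k\ell$ outside this ball. Projecting it along geodesics to the
$\epsilon$--sphere about $v$ does not increase its length. So the
directions of $e$ and $e'$ are joined in the link of $v$ by a path of
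length at most $k\ell/\sinh\epsilon$.

The link is locally finite and has finitely many shapes. Hence for given
$e$ and $v$ there are only finitely many possible $e'$. Going around the
circuit one edge at a time, we see that each edge lies in finitely many
circuits with at most $k$ edges.
\end{proof}

\section{Main result}

\begin{thm}\label{thm:main}
Let $M$ be a compact topological $n$--manifold with $n\ge2$ and $n\ne5$.
Then there is a modification from $M$ to a manifold $R$ such that the pair
$(R,\bd R)$ is hyperbolic. If $M$ is PL, this also holds for $n=5$, and
$R$ can be taken to be PL.
\end{thm}

\begin{proof}
For PL manifolds, and so for all manifolds of dimension $\le3$, combine
Lemma~\ref{lem:PL} with Proposition~\ref{prop:hyp}.

\emph{The case $n\ge6$.}
For a compact $n$--manifold $M$, let $c(M)$ be the least number of open
sets that cover $M$ and on each of which $\Delta(M)$ restricts to zero.
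This number is finite because $M$ is covered by finitely many charts. We
argue by induction on $c=c(M)$. If $c=0$, then $M$ is empty.

Let $U_1,\dots,U_c$ be such a cover, and put
\[
A=M\setminus(U_2\cup\dots\cup U_c).
\]
This is a compact subset of $U_1$. Since $\Delta(U_1)=0$ and $n\ge6$, we
can give $U_1$ a PL structure. Choose a compact PL domain $V\subset U_1$
that is a neighborhood of $A$ in $M$. Let $E$ be its frontier, so that
$\bd V=E\cup(V\cap\bd M)$ and $A\cap E=\emptyset$. Triangulate $V$ so
finely that the union $J$ of all closed simplices meeting $A$ is disjoint
from $E$.

Apply Lemma~\ref{lem:glue} to the trivial modification of $M$ and the
modification of $V$ given by Lemma~\ref{lem:PL}. We get a modification
from $M$ to
\[
M'=\overline{M\setminus V}\cup V',\qquad V'=R(V,\bd V).
\]
The associated tangential map $f\colon M'\to M$ equals $\rho$ on $V'$ and
the identity elsewhere.

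Put $J'=f^{-1}(J)$. By~\eqref{eq:preimage}, $J'=R(J,J\cap\bd V)$, and
$J'\cap\bd V'=J\cap\bd V$ is disjoint from $E$. Let $D$ be a derived
neighborhood of $J'$ in the PL manifold $V'$, small enough to miss $E$.
Then $D$ is a domain in $M'$, and $D\cap\bd M'=D\cap\bd V'$ is a derived
neighborhood of $J\cap\bd V$ in $\bd V'$. By Proposition~\ref{prop:hyp}
and Lemma~\ref{lem:formal}(1), the pair $(D,D\cap\bd M')$ is hyperbolic.

Now consider the compact $n$--manifold $C=\overline{M'\setminus D}$. It
misses $J'$, which contains $f^{-1}(A)$. So $C$ is covered by the sets
$C\cap f^{-1}(U_i)$ with $2\le i\le c$. Since $f$ is tangential,
$\Delta(C)=(f|_C)^*\Delta(M)$ vanishes on each of them. Thus
$c(C)\le c-1$. By induction there is a modification from $C$ to a manifold
$R_C$ with $(R_C,\bd C)$ hyperbolic. By Lemma~\ref{lem:glue} there is then
a modification from $M$ to
\[
R=D\cup R_C .
\]
Consider the inclusions $\bd R\subset\bd R\cup D\subset R$, where
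$\bd R=\bd M'$. We have
\[
D\cap\bd R=D\cap\bd M',\qquad R_C\cap(\bd R\cup D)=\bd C .
\]
By Lemma~\ref{lem:formal}(2), the pairs $(\bd R\cup D,\bd R)$ and
$(R,\bd R\cup D)$ are hyperbolic. By Lemma~\ref{lem:formal}(3), so is
$(R,\bd R)$.

\emph{The case $n=4$.}
Here we use the $E_8$--manifold, as in~\cite{DJ}. We may assume that $M$
is connected. The Kirby--Siebenmann invariant of $M$ relative to its
boundary lies in $\Z/2$ and is additive under connected sum. If it is
zero, then $M\#k(S^2\times S^2)$ is smoothable for some $k$ (see Freedman
and Quinn~\cite[Sections~8.6, 10.2]{FQ}). Freedman's manifold $\mathcal E$
with intersection form $E_8$ has nonzero invariant, and it is the union of
a smooth plumbing and a compact contractible manifold. Therefore one of
\[
M\#k(S^2\times S^2),\qquad
M\#\mathcal E\#\overline{\mathcal E}\#k(S^2\times S^2)
\]
has the form $M_1=V\cup F$, where $V$ is smoothable and $F$ is either
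empty or a contractible domain in the interior.

Let $\mathcal E_0$ be $\mathcal E$ minus an open ball. It is homotopy
equivalent to a wedge of $2$--spheres and has $w_2=0$, so it is stably
parallelizable. Thus $S^2\times D^3$ and $\mathcal E_0\times[0,1]$ are
stably parallelizable, and each is a modification of a $4$--ball in its
boundary. By Lemma~\ref{lem:glue} there is a modification from $M$ to
$M_1$, and hence one from $M$ to $R=R(V,\bd V)\cup F$.

The pair $(\bd R\sqcup F,\bd R)$ is hyperbolic because $F$ is contractible
or empty. The pair $(R,\bd R\sqcup F)$ is hyperbolic by
Proposition~\ref{prop:hyp} and Lemma~\ref{lem:formal}(2). Now apply
Lemma~\ref{lem:formal}(3).
\end{proof}

Items (II) and (III) are trivial in dimensions $0$ and $\le1$
respectively. In the other dimensions we prove a little more.

\begin{proof}[Proof of (II) of the abstract]
Suppose that $B=\bd M$, where $M$ is a compact connected manifold of
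dimension $\neq5$ and the components of $B$ are aspherical. Take $R$ from
Theorem~\ref{thm:main}, and let $\phi$ be the identity of $B$. Then
$(R,B)$ is good. That is, $R$ is aspherical, $B$ is incompressible in $R$,
and $\pi_1(R)$ is hyperbolic relative to the fundamental groups of the
components of $B$. If $M$ is orientable, so is $R$.
\end{proof}

\begin{proof}[Proof of (III) of the abstract]
Apply Theorem~\ref{thm:main} to the closed manifold $M$ and take
$K=\emptyset$. Then $R$ is aspherical and $\pi_1(R)$ is hyperbolic. The
modification is a cobordism between $M$ and $R$, and its retraction
restricts to a tangential map $R\to M$ of degree one (mod $2$ if $M$ is
not orientable).
\end{proof}

\begin{rmk}\label{rmk:block}
One may use the original block of~\cite{CD} instead of that
of~\cite{BRR}. In Definition~\ref{defn:mod}, drop the condition on
components and replace ``tangential'' by $g^*\Delta(M)=\Delta(Q)$. Then
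Lemma~\ref{lem:PL} holds because both classes are zero. In
Lemma~\ref{lem:glue}, the class $\Delta(Q')-r^*\Delta(Q)$ vanishes on $Q$
and on $Q_V$. It is therefore zero by the Mayer--Vietoris sequence, as
$H^3(Q_V;\Z/2)\to H^3(V;\Z/2)$ is onto. The proof of
Theorem~\ref{thm:main} is unchanged, and in the next section one keeps
only the component of $N$ that contains $W$.
\end{rmk}

\section{Closed aspherical manifolds with nonzero simplicial volume}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
We first find a compact $n$--manifold $R$ without closed components, such
that $\bd R=\bd W$, the pair $(R,\bd R)$ is hyperbolic, and the inclusion
$\bd W\to W$ extends to a map $R\to W$. If $n\neq5$ or $W$ is PL,
Theorem~\ref{thm:main} with $M=W$ provides it.

In the remaining case $\bd W$ is a triangulable $4$--manifold, so it is PL
by the Poincar\'e conjecture, and hence smoothable. The inclusion
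$i\colon\bd W\to W$ pulls back the Stiefel--Whitney classes and kills the
mod $2$ fundamental class. So all numbers
$\langle w_I(\bd W)\cup i^*x,[\bd W]\rangle$ vanish, where
$x\in H^*(W;\Z/2)$ and $w_I$ is a monomial in the Stiefel--Whitney
classes. By Conner and Floyd~\cite[Theorem~17.2]{CF}, this implies that
$i$ extends over a compact smooth manifold $V$ with $\bd V=\bd W$. Discard
the closed components of $V$ and put $R=R(V,\bd V)$.

Let $N=R\cup_{\bd W}W$. This is a closed connected manifold that retracts
onto $W$. Since $(R,\bd R)$ is hyperbolic and $W$ is aspherical, the pair
$(N,W)$ is good. Thus $N$ is aspherical and $\pi_1(N)$ is hyperbolic
relative to $\pi_1(W)$. The last assertion of the theorem follows
from~(T).

For the simplicial volume we use a collapse, as in~\cite{Bel06}. Let
$\hat N=\hat R\cup\hat W$ be $N$ if $N$ is orientable, and its orientable
double cover otherwise. The space $Z=\hat N/\hat W$ is obtained by
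attaching $\hat R$ to a point, so $Z$ is aspherical and $\pi_1(Z)$ is
hyperbolic. Every component of $\hat W$ has boundary, so
$H_n(\hat W;\R)=0$, and the image $z\in H_n(Z;\R)$ of $[\hat N]$ is
nonzero.

By Mineyev~\cite{Min}, every real cohomology class of degree $\ge2$ of a
hyperbolic group is bounded. Hence some bounded cocycle is nonzero on $z$,
and $z$ has positive $\ell^1$--seminorm. Maps do not increase this
seminorm, so $\|\hat N\|>0$, and therefore $\|N\|>0$.
\end{proof}

\begin{rmk}\label{rmk:extra}
If $n\ne5$ or $W$ is PL, then $N$ is the boundary of a modification of
$W$. So $N$ bounds, and the retraction $N\to W$ is tangential. If $W$ is
PL, so is $N$. In all cases $\pi_1(W)$ is a proper subgroup of $\pi_1(N)$,
because $H_n(W;\Z/2)=0$ and $H_n(N;\Z/2)\neq0$.
\end{rmk}

The next statement is the topological counterpart
of~\cite[Theorem~3.1]{Bel06}.

\begin{thm}\label{thm:several}
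Let $B_1,\dots,B_m$ be closed aspherical $n$--manifolds, $n\ge1$, with
$\pi_1(B_j)$ hyperbolic relative to a finite family $\mathcal P_j$. Let
$d\ge1$. If $(n,d)=(4,1)$, assume that the $B_j$ are triangulable. Then
the products $B_j\times D^d$ embed disjointly in a closed aspherical
$(n{+}d)$--manifold $N$ of positive simplicial volume, such that $N$
retracts onto each $B_j$ and $\pi_1(N)$ is hyperbolic relative to
$\bigcup_j\mathcal P_j$.
\end{thm}

\begin{proof}
Join the manifolds $B_j\times D^d$ by $m-1$ one-handles to get a connected
manifold $W$. It is aspherical and retracts onto each $B_j$. Its
fundamental group is the free product of the groups $\pi_1(B_j)$, so it is
hyperbolic relative to them. If $n+d=5$, then $\bd W$ is triangulable,
either by assumption or because $n\le3$. Apply Theorem~\ref{thm:closing}
and then (T) twice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro} and of (I) of the abstract]
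Take $m=d=1$ in Theorem~\ref{thm:several}. For (I), view $\pi_1(B)$ as
hyperbolic relative to itself. (The case $n=4$, $d=2$ gives the
$6$--manifold mentioned in the introduction.)
\end{proof}

Item (III) in the abstract of~\cite{Bel06} makes any finite aspherical
complex a retract of a closed aspherical manifold with relatively
hyperbolic fundamental group. There the peripheral subgroup is a larger
group produced by the reflection group trick. We can now prescribe it
exactly.

\begin{cor}
Let $K$ be a finite aspherical simplicial complex of dimension $k\ge1$,
and let $n\ge2k+1$. Then $K$ is a retract of a closed aspherical PL
$n$--manifold of positive simplicial volume whose fundamental group is
hyperbolic relative to the single subgroup $\pi_1(K)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:closing} and Remark~\ref{rmk:extra} to a regular
neighborhood of $K$ in $\R^n$.
\end{proof}

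\section{Applications to triangulations}

By Galewski and Stern~\cite{GS} and Manolescu~\cite{Man}, a closed
manifold of dimension $\ge5$ with $\Sq^1\Delta\neq0$ is not triangulable.
There are closed orientable $6$--manifolds with $\Sq^1\Delta\ne0$
(see~\cite[Section~2, Remark~(b)]{DFL}). This obstruction can disappear in
a finite cover. To prevent that, we amalgamate with a group that is not
residually finite, which is a standard way of forcing elements to die in
finite quotients.

\begin{thm}\label{thm:virtual}
Let $K$ be a finite aspherical simplicial $2$--complex whose fundamental
group $H$ is not residually finite. For each $n\ge7$ there is a closed
orientable aspherical $n$--manifold $N$ of positive simplicial volume such
that $\pi_1(N)$ is hyperbolic relative to finitely many copies of $H$, and
no finite cover of $N$ is triangulable.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:main} to a closed connected orientable
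$6$--manifold with $\Sq^1\Delta\neq0$. A tangential degree one map is
injective on mod $2$ cohomology and pulls back $\Delta$. So we get a
closed orientable aspherical $6$--manifold $B$ with
$\Sq^1\Delta(B)\ne0$ and with $\pi=\pi_1(B)$ hyperbolic.

Take finitely many nontrivial generators of $\pi$, replace each by a
generator of the maximal cyclic subgroup containing it, and keep one from
each conjugacy class of these subgroups. The resulting elements
$g_1,\dots,g_s$ normally generate $\pi$. The subgroups
$\langle g_i\rangle$ form a malnormal quasiconvex family, so $\pi$ is
hyperbolic relative to them~\cite[Theorem~7.11]{Bow}.

The manifold $B$ has a handle decomposition~\cite[Essay~III]{KS}, and the
union of the $0$-- and $1$--handles is smoothable and carries $\pi$. So
the $g_i$ are represented by disjoint copies of $S^1\times D^5$ in $B$,
and hence by disjoint copies of $S^1\times D^{n-2}$ in the boundary of
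$B\times D^{n-6}$.

Let $P$ be a regular neighborhood of $K$ in $\R^n$. Choose a nontrivial
$a\in H$ that dies in every finite quotient of $H$. It has infinite order
because $K$ is aspherical. By general position it is represented by a copy
of $S^1\times D^{n-2}$ in $\bd P$. Glue $s$ copies of $P$ to
$B\times D^{n-6}$ along these sets, identifying $a$ in the $i$th copy with
$g_i$. The result $W$ is a compact orientable manifold with boundary. It
is aspherical, being a tree of aspherical spaces with $\pi_1$--injective
edge spaces.

By Dahmani~\cite[Theorem~0.1(2)]{Dah}, amalgamating a relatively
hyperbolic group with a finitely generated group $H$ along a peripheral
subgroup gives a relatively hyperbolic group in which $H$ replaces that
subgroup. So $\pi_1(W)$ is hyperbolic relative to the $s$ copies of $H$.
Let $N\supset W$ be given by Theorem~\ref{thm:closing}. It is orientable
by Remark~\ref{rmk:extra}, and by (T) its fundamental group is as claimed.

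Any homomorphism from $\pi_1(N)$ to a finite group kills each copy of $a$,
hence each $g_i$, hence $\pi$. So the open subset $B\times\R^{n-6}$ of $N$
lifts to every finite cover $\hat N$. On this lift $\Sq^1\Delta(\hat N)$
restricts to $\Sq^1\Delta(B)\neq0$. Thus $\hat N$ is not triangulable.
\end{proof}

For example, $H$ can be the Baumslag--Solitar group $BS(2,3)$.

\begin{proof}[Proof of (IV) of the abstract]
Building on~\cite{OAI}, Sandhu and Thom~\cite{ST} constructed a finite
locally $\CAT(-1)$ $2$--complex whose fundamental group is not sofic, and
so is not residually finite. Use this complex in
Theorem~\ref{thm:virtual}. Then $\pi_1(N)$ is hyperbolic by~(T).
\end{proof}

\begin{rmk}
The Borel conjecture holds for hyperbolic groups in dimensions $\ge5$ (see
Bartels and L\"uck~\cite{BL}). Hence in (IV) no finite cover of $N$ is
even homotopy equivalent to a closed triangulable manifold.
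\end{rmk}

\section{Questions}

\begin{quest}
Does Theorem~\ref{thm:main} hold for $n=5$? Our induction breaks down
because the $4$--dimensional boundary of the unfinished part $C$ need not
be smoothable, even when $\Delta(C)=0$. A positive answer would extend (I)
and (II) to dimension four. It would also give a nontriangulable closed
aspherical $5$--manifold, whose existence is left open in~\cite{DFL}.
\end{quest}

\begin{quest}
Do the manifolds in (III) admit locally $\CAT(-1)$ metrics, and are their
fundamental groups virtually special? For related results in the
triangulated setting see~\cite{LR,AOS}.
\end{quest}

\begin{quest}
Does (IV) hold for $n=6$? It fails for $n=5$, since closed orientable
$5$--manifolds are triangulable (see~\cite[Section~2, Remark~(b)]{DFL}).
\end{quest}

\end{document}
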